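\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Nonremovable sets for quasiregular mappings]{Bounded quasiregular mappings with singularities in any set of positive dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact subset of $\R^n$, $n\geq 2$, is removable for bounded quasiregular mappings if and only if it has Hausdorff dimension zero. For all large $K$, we also construct Cantor sets of dimension $n/(K+1)$ that are not removable for bounded $K$-quasiregular mappings. This is the critical dimension predicted by Iwaniec and Martin.
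\end{abstract}

\maketitle

\section{Introduction}

Painlev\'e's problem asks which compact sets are removable for bounded analytic functions. Its counterpart in $\R^n$ concerns quasiregular mappings, for which we refer to the monographs \cite{IMBook} and \cite{RickBook}. A continuous mapping $f\in W^{1,n}_{\mathrm{loc}}(\Omega;\R^n)$ on an open set $\Omega\subseteq\R^n$ is \emph{$K$-quasiregular} if
$$|Df|^n\leq K\det Df\quad\text{almost everywhere},$$
where $|\cdot|$ is the operator norm. It is \emph{quasiregular} if this holds for some $K$. A compact set $E$ is \emph{removable} for a class of quasiregular mappings if, for each open set $\Omega\supseteq E$, each mapping of $\Omega\setminus E$ in that class extends quasiregularly to $\Omega$.

Sets of small Hausdorff dimension (written $\dim$) are removable. This was proved by Iwaniec and Martin \cite{IM} for even $n$, and by Iwaniec \cite{Iwaniec} in general.

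\begin{theorem}[Iwaniec--Martin, Iwaniec]\label{Iw}
For $n\geq2$ and $K\geq1$ there is $\epsilon(n,K)>0$ such that each compact set $E\subseteq\R^n$ with $\dim E<\epsilon(n,K)$ is removable for bounded $K$-quasiregular mappings.
\end{theorem}

Iwaniec and Martin conjectured that $\Hd^{n/(K+1)}(E)=0$ suffices; see \cite[Section~10.3]{Martin}. We are concerned with the opposite direction. Which sets fail to be removable, and how small can they be?

In the plane there are good answers. Astala \cite{Astala} showed that the critical dimension is $2/(K+1)$, and nonremovable sets of exactly this dimension were found in \cite{ACMOU}. For $\alpha$-H\"older continuous mappings, the corresponding examples have dimension $2(1+\alpha K)/(K+1)$ \cite{Clop}, \cite{CU}. Moreover, a theorem of Bishop \cite{Bishop} implies that each compact planar set of positive dimension has a quasiconformal image of dimension greater than one, and so is nonremovable for some $K$. All of these examples compose a quasiconformal mapping with an analytic function such as a Cauchy transform. No such function is available when $n\geq3$. Nevertheless, Rickman \cite{Rickman} obtained the following result.

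\begin{theorem}[Rickman]\label{Rick}
There are Cantor sets in $\R^3$ of arbitrarily small Hausdorff dimension that are not removable for bounded quasiregular mappings.
\end{theorem}

To our knowledge, Theorem~\ref{Rick} has not been extended to any dimension $n\geq4$, and no example has reached the exponent $n/(K+1)$ in any dimension $n\geq3$. We settle both matters. Our first result shows that no special choice of the set is needed.

\begin{theorem}\label{every}
Let $n\geq2$ and $0<\alpha<1$, and let $E\subseteq\R^n$ be a compact set with $\dim E>n\alpha$. Then there is a bounded $\alpha$-H\"older continuous mapping $f\colon\R^n\to\R^n$ whose restriction to $\R^n\setminus E$ is quasiregular and has no quasiregular extension to $\R^n$.
\end{theorem}

The threshold $n\alpha$ is optimal. Compact sets with $\Hd^{n\alpha}(E)=0$ are removable for $\alpha$-H\"older quasiregular mappings; this is essentially due to Koskela and Martio \cite{KM}, and we include a proof in Proposition~\ref{converse}. Together, Theorems~\ref{Iw} and~\ref{every} solve Painlev\'e's problem for the class of all bounded quasiregular mappings.

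\begin{corollary}\label{painleve}
A compact set $E\subseteq\R^n$, $n\geq2$, is removable for bounded quasiregular mappings if and only if $\dim E=0$.
\end{corollary}

Our second result takes the dilatation into account. Here and below, $0$-H\"older means continuous.

\begin{theorem}\label{sharp}
For each $n\geq2$ there is $K_0(n)$ with the following property. Let $K\geq K_0(n)$ and $0\leq\alpha<1$, set
$$d=\frac{n(1+\alpha K)}{K+1},$$
and let $\omega$ be any gauge function with $\omega(r)/r^d\to0$ as $r\to0$. Then there is a Cantor set $E\subseteq\R^n$ with $\dim E=d$ and $\Hd^\omega(E)=0$, and a bounded $\alpha$-H\"older mapping $f\colon\R^n\to\R^n$ whose restriction to $\R^n\setminus E$ is $K$-quasiregular and has no quasiregular extension to $\R^n$.
\end{theorem}

The case $\alpha=0$ shows that, for $K\geq K_0(n)$, the gauge $r^{n/(K+1)}$ in the Iwaniec--Martin conjecture cannot be replaced by any gauge of smaller order. Finally, a dilatation of nearly the same order works for every set of a given dimension.

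\begin{theorem}\label{quant}
Let $n\geq 2$ and $0<s\leq n$. A compact set $E\subseteq\R^n$ with $\Hd^s(E)>0$ is not removable for bounded $K$-quasiregular mappings when
$$K\geq\frac{C(n)}{s}\log\frac{2n}{s}.$$
\end{theorem}

The proofs use the `similarity elevator' of Balogh, Tyson, and Wildrick \cite{BTW}, which goes back to Gehring and V\"ais\"al\"a \cite{GV}. A generating mapping is copied into its own holes by similarities, so that the dilatation never accumulates. In \cite{BTW} the images of the holes are disjoint, and the outcome is a homeomorphism. We fold the generating mapping so that these images \emph{cover} the image of the parent, although each of them is smaller than it. The covering makes the singularities nonremovable, and the decrease in size keeps the mapping bounded. Theorem~\ref{quant} also borrows from \cite{BTW} the use of boxes that are not cubes.

The fold has two ancestors. Mapping a cell to the outside of a cell is Alexander's device for building branched covers \cite{Alexander}. Replacing a similarity on a ball by a radial power mapping of the opposite orientation is the way Iwaniec and Martin \cite{IMBook} produce irregular weakly quasiregular mappings in $W^{1,p}$, $p<nK/(K+1)$. Hencl and Zhang \cite{HZ} recently gave bounded continuous examples in that range. However, a weakly quasiregular mapping need not be quasiregular off any small closed set, and an exact packing by balls accumulates on whole spheres. We therefore work with finite tilings. Our choice of parameters in Theorem~\ref{sharp} parallels the planar examples cited above, and the strategy of passing to a well-separated Cantor subset of a given set is that of \cite{Bishop}.

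Some restriction on $K$ is needed in Theorem~\ref{sharp} when $n\geq3$, because nonconstant $1$-quasiregular mappings are then M\"obius transformations. We do not know the best value of $K_0(n)$, or whether the logarithm in Theorem~\ref{quant} is necessary.

\section{Quasiregular mappings and iterated similarities}

\subsection{Generating mappings}
It is convenient to build mappings that reverse orientation, and to compose with a reflection at the end. We therefore work with the inequality
\begin{equation}\label{dist}
|D\phi|^n\leq-K\det D\phi.
\end{equation}
It is unaffected by composition, on either side, with orientation preserving similarities. Precomposition with an orientation preserving $L$-bi-Lipschitz mapping multiplies $K$ by at most $L^{2n}$.

Most of our mappings are \emph{radial}, that is, of the form $\phi(x)=R(x)x/|x|$ with $R$ positive and locally Lipschitz. For such a mapping,
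$$\det D\phi=\left(\frac{R}{|x|}\right)^{n-1}\partial_rR\qquad\text{and}\qquad|D\phi|\leq\frac{R}{|x|}+|\nabla R|$$
almost everywhere, where $\partial_r$ is the radial derivative. Hence, for $a>0$,
\begin{equation}\label{radial}
\text{if }\ \partial_rR\leq-\frac{aR}{|x|}\ \text{ and }\ |\nabla R|\leq\frac{CR}{|x|},\ \text{ then \eqref{dist} holds with }K=\frac{(1+C)^n}{a}.
\end{equation}
If $R$ is a constant multiple of $|x|^{-a}$ with $0<a\leq1$, then $D\phi$ has singular values $R/|x|$, repeated $n-1$ times, and $aR/|x|$. In this case \eqref{dist} holds with exactly $K=1/a$.

Let $Q$ and $S$ be the closed unit balls of norms $\|\cdot\|_Q$ and $\|\cdot\|_S$ on $\R^n$. Put
$$\theta(x)=\frac{\|x\|_Q}{\|x\|_S}\,x,\qquad\theta(0)=0.$$
This mapping is bi-Lipschitz and takes $Q$ onto $S$. It is the identity if $Q=S$.

\begin{definition}\label{gen}
A Lipschitz mapping $\phi\colon Q\to\R^n$ is a \emph{$K$-generating mapping} for $(Q,S)$, with $N\geq1$ \emph{holes} and \emph{ratios} $(t,\tau)$, if there are orientation preserving similarities $h_1,\dots,h_N$ of ratio $t$ and $g_1,\dots,g_N$ of ratio $\tau$ such that
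\begin{enumerate}
\item the holes $h_i(Q)$ are disjoint and lie in the interior of $Q$,
\item $\phi=\theta$ on $\partial Q$, and $\phi=g_i\circ\theta\circ h_i^{-1}$ on $h_i(Q)$,
\item inequality \eqref{dist} holds almost everywhere outside the holes.
\end{enumerate}
We say that $\phi$ has \emph{size at most $A$} if $\sup_Q|\phi-\theta|\leq A\tau$ and $\Lip(\phi-\theta)\leq A\tau/t$.
\end{definition}

No separation is required of the sets $g_i(S)$, and $\tau$ may exceed $1$.

\subsection{Quasiregular generated mappings}
We allow the generating mapping to change from hole to hole. Begin with the empty word. To each word $w$ that has been produced, assign a generating mapping $\phi_w$ for $(Q,S)$, with similarities $h_{w,i}$ and $g_{w,i}$, $1\leq i\leq N_w$. The words $wi$ are the \emph{children} of $w$. Let $H_\emptyset$ and $G_\emptyset$ be the identity, and set
$$H_{wi}=H_w\circ h_{w,i},\qquad G_{wi}=G_w\circ g_{w,i},\qquad Q_w=H_w(Q).$$
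Write $t_w$ and $\tau_w$ for the ratios of $H_w$ and $G_w$, and $|w|$ for the length of $w$. The \emph{limit set} is
$$E_\infty=\bigcap_{k\geq0}E_k,\qquad\text{where }E_k=\bigcup_{|w|=k}Q_w.$$

The construction starts from the bounded Lipschitz mapping
$$\Phi_0(x)=\frac{\theta(x)}{\max\{1,\|x\|_Q\}^2}.$$
By \eqref{radial}, it satisfies \eqref{dist} outside $Q$ with a constant $K_*=K_*(Q,S)$.

\begin{proposition}\label{elevator}
Let $K\geq K_*$ and $0\leq\alpha<1$. Suppose that each $\phi_w$ is a $K$-generating mapping of size at most $A$, and that there are constants $C$ and $0<q<1$ such that
\begin{equation}\label{decay}
\tau_w\leq Cq^{|w|}t_w^\alpha\qquad\text{for every word }w.
\end{equation}
Then there is a bounded $\alpha$-H\"older mapping $f\colon\R^n\to\R^n$ that is $K$-quasiregular on $\R^n\setminus E_\infty$. For each compact set $E\supseteq E_\infty$, the restriction of $f$ to $\R^n\setminus E$ has no quasiregular extension to $\R^n$.
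\end{proposition}

\begin{proof}
Define $\Phi_{k+1}=\Phi_k$ outside $E_k$, and
$$\Phi_{k+1}=G_w\circ\phi_w\circ H_w^{-1}\quad\text{on }Q_w,\qquad|w|=k.$$
By induction and Definition~\ref{gen}(2), we have $\Phi_k=G_w\circ\theta\circ H_w^{-1}$ on $Q_w$ when $|w|=k$. Thus $\Phi_{k+1}$ and $\Phi_k$ agree on $\partial Q_w$, and each $\Phi_k$ is Lipschitz. By similarity invariance, $\Phi_k$ satisfies \eqref{dist} almost everywhere outside $E_k$.

Let $|w|=k$. On $Q_w$, the difference $\Delta_k=\Phi_{k+1}-\Phi_k$ is bounded by $A\tau_{w1}$ and has Lipschitz constant at most $A\tau_{w1}/t_{w1}$. By \eqref{decay}, $|\Delta_k|\leq ACq^k$, and for $x,y\in Q_w$,
$$|\Delta_k(x)-\Delta_k(y)|\leq2A\tau_{w1}\min\left\{1,\frac{|x-y|}{t_{w1}}\right\}\leq2ACq^k|x-y|^\alpha.$$
Since $\Delta_k$ vanishes outside the interiors of the disjoint sets $Q_w$, the last bound holds on all of $\R^n$ with twice the constant. Summing over $k$, we see that $\Phi_k$ converges uniformly to a bounded $\alpha$-H\"older mapping $\Phi$.

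Let $f$ be $\Phi$ followed by a reflection. Each point outside $E_\infty$ has a neighborhood that misses some $E_k$, and $\Phi=\Phi_k$ there. Hence $f$ is $K$-quasiregular on $\R^n\setminus E_\infty$.

A quasiregular extension of $f|_{\R^n\setminus E}$ to $\R^n$ would be bounded, as $E$ is compact. By Liouville's theorem for quasiregular mappings \cite[Chapter~III]{RickBook}, it would be constant. This is impossible, because $\Phi=\Phi_0$ is injective outside $Q$.
\end{proof}

\subsection{Folding along a tiling}
The simplest generating mapping for $(S,S)$ is the \emph{fold}
\begin{equation}\label{fold}
p_\lambda(x)=\frac{x}{\max\{\|x\|_S,1/\lambda\}^2},\qquad\lambda>1.
\end{equation}
It satisfies Definition~\ref{gen}(3) by \eqref{radial}, and it has one hole and ratios $(1/\lambda,\lambda)$. Iterating it produces a pole. The next observation divides a pole into several weaker ones, at no cost in dilatation.

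\begin{proposition}\label{tiling}
Suppose that $S$ is the union of sets $\gamma_1(S),\dots,\gamma_N(S)$ with disjoint interiors, where the $\gamma_i$ are orientation preserving similarities of ratio $\kappa$. Let $p$ be a $K$-generating mapping for $(S,S)$ with one hole, ratios $(t,\tau)$, and size at most $A$. Then
$$P=\gamma_i\circ p\circ\gamma_i^{-1}\quad\text{on }\gamma_i(S),\qquad i=1,\dots,N,$$
defines a $K$-generating mapping for $(S,S)$ with $N$ holes, ratios $(\kappa t,\kappa\tau)$, and size at most $A$.
\end{proposition}

\begin{proof}
Each piece of $P$ is the identity on the boundary of its tile. So $P$ is well defined, Lipschitz, and the identity on $\partial S$. If $h$ and $g$ are the similarities belonging to $p$, then $\gamma_i\circ h$ and $\gamma_i\circ g$ serve for $P$. The holes lie in the interiors of distinct tiles, and \eqref{dist} is preserved. Finally, conjugation by $\gamma_i$ multiplies the supremum of $|p(x)-x|$ by $\kappa$ and does not change the Lipschitz constant of $p(x)-x$. As $S$ is convex, this gives the bound on the size.
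\end{proof}

The holes can then be moved by a homeomorphism of the kind used in \cite{GV} and \cite{BTW}. All cubes below have sides parallel to the axes, and a \emph{homothety} is a mapping $x\mapsto cx+v$ with $c>0$.

\begin{proposition}\label{move}
Let $n\geq2$, and let $A_1,\dots,A_N$ and $B_1,\dots,B_N$ be two families of disjoint closed cubes in the interior of $Q=[-1,1]^n$. There is an orientation preserving bi-Lipschitz homeomorphism of $Q$ that is the identity on $\partial Q$ and maps each $A_i$ onto $B_i$ by a homothety.
\end{proposition}

\begin{proof}
Since $n\geq2$, the space of ordered $N$-tuples of distinct points in the interior of $Q$ is connected. We may therefore deform the first family smoothly into the second through disjoint cubes: shrink the cubes, move their centers, and enlarge them again. Using cutoff functions, extend the velocities of these homothetic motions to a smooth time-dependent vector field with compact support in the interior of $Q$. Its flow gives the required mapping.
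\end{proof}

\section{Nonremovable sets of the critical dimension}

To obtain the exact dilatation, we replace the fold \eqref{fold} by one that is round except near its two ends.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $Q=S=[-1,1]^n$ and $b=4\sqrt n$. Define radial mappings
$$T\colon Q\setminus B(0,1/2)\to\R^n\qquad\text{and}\qquad T'\colon\ovl B(0,1/2)\setminus\operatorname{int}(b^{-1}Q)\to\R^n$$
by requiring that they be affine on each ray and satisfy
$$T(x)=x\ \text{ on }\partial Q,\qquad T(x)=T'(x)=bx\ \text{ for }|x|=\tfrac12,\qquad T'(x)=b^2x\ \text{ on }\partial(b^{-1}Q).$$
The moduli of these boundary values are at most $\sqrt n$, equal to $2\sqrt n$, and at least $4\sqrt n$, respectively. So $|T|$ and $|T'|$ are Lipschitz, bounded below, and decrease along rays at a definite rate. By \eqref{radial}, both mappings satisfy \eqref{dist} with a constant $K_0(n)$, which we take to be at least $K_*$.

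Fix $K\geq K_0(n)$. For $0<u\leq1$, define $p\colon Q\to\R^n$ by
$$p(x)=\begin{cases}
T(x)&\text{if }|x|\geq1/2,\\
b\,(2|x|)^{-1-1/K}x&\text{if }u/2\leq|x|\leq1/2,\\
u^{-1/K}\,T'(x/u)&\text{if }|x|\leq u/2\text{ and }x\notin(u/b)Q,\\
b^2u^{-1-1/K}x&\text{if }x\in(u/b)Q.
\end{cases}$$
The formulas agree on the common boundaries, and the second satisfies \eqref{dist} with the constant $K$. Moreover,
$$\sup|p|\leq C(n)u^{-1/K}\qquad\text{and}\qquad\Lip p\leq C(n)u^{-1-1/K}.$$
Thus $p$ is a $K$-generating mapping with one hole, ratios $(u/b,\,bu^{-1/K})$, and size bounded in terms of $n$.

Tile $Q$ by $m^n$ congruent cubes. Proposition~\ref{tiling} gives a $K$-generating mapping $P_m$ with $m^n$ holes, size bounded in terms of $n$, and ratios
$$t=\frac{u}{bm},\qquad\tau=\frac{b\,u^{-1/K}}{m}.$$
We determine $u$ from $m$ by the equation
$$u^{\alpha+1/K}=2\,b^{1+\alpha}m^{\alpha-1}.$$
Since $\alpha<1$, we have $u\leq1$ for all large $m$. Substitution gives
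\begin{equation}\label{params}
\tau=\tfrac12\,t^\alpha\qquad\text{and}\qquad t=c\,m^{-n/d},\qquad\text{where }c=b^{-1}\bigl(2b^{1+\alpha}\bigr)^{K/(1+\alpha K)}\geq1.
\end{equation}

Let $m_1,m_2,\dots$ be large integers, to be chosen below, and assign $P_{m_k}$ to each word of length $k-1$. By \eqref{params}, $\tau_w=2^{-|w|}t_w^\alpha$. Proposition~\ref{elevator} now provides the mapping $f$, and $E=E_\infty$ is a Cantor set.

It remains to measure $E$. The set $E_k$ consists of $M_k=(m_1\cdots m_k)^n$ cubes of a common side length $2\ell_k$, and \eqref{params} gives
$$M_k\ell_k^d=c^{dk}.$$
Enlarging $\omega$ if necessary, we may assume that $\omega(r)\geq r^d/\log(1/r)$ for small $r$. The constant $c$ does not depend on the integers $m_k$, so we may choose them successively so large that
$$M_k\,\omega(2\sqrt n\,\ell_k)=c^{dk}\,\frac{\omega(2\sqrt n\,\ell_k)}{\ell_k^d}\leq\frac1k.$$
Hence $\Hd^\omega(E)=0$, and in particular $\dim E\leq d$.

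For the lower bound, let $\mu$ be the probability measure on $E$ that gives each cube of $E_k$ the mass $1/M_k\leq\ell_k^d$. Consider a ball $B$ of radius $r$, where $\ell_{k+1}\leq r<\ell_k$. The cubes of $E_k$ are divided into tiles of side $2\ell_k/m_{k+1}$ and mass $1/M_{k+1}$, and $B$ meets at most $C(1+rm_{k+1}/\ell_k)^n$ of them. Since $d\leq n$,
$$\mu(B)\leq\frac{C}{M_{k+1}}+\frac{C}{M_k}\left(\frac r{\ell_k}\right)^n\leq Cr^d.$$
The mass distribution principle yields $\dim E\geq d$.
\end{proof}

\section{Singularities in a prescribed set}

We will use Frostman's lemma \cite[Theorem~8.8]{Mattila}: a compact set $E$ with $\Hd^s(E)>0$ carries a Borel probability measure $\mu$ such that, for some constant $C_\mu$,
\begin{equation}\label{frostman}
\mu(F)\leq C_\mu(\diam F)^s\qquad\text{for every Borel set }F.
\end{equation}

\subsection{The optimal H\"older exponent}
We arrange that the volume of the image of a hole is controlled by the mass of that hole.

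\begin{proof}[Proof of Theorem~\ref{every}]
Let $Q=S=[-1,1]^n$. We may assume that $E\subseteq R_\emptyset:=\frac12Q$. Fix $s$ with $n\alpha<s<\dim E$ and a measure $\mu$ as in \eqref{frostman}. Choose an integer $m\geq2$ so large that
\begin{equation}\label{choose m}
12^n\Lambda\,m^{-s}\leq2^{-n}m^{-n\alpha},\qquad\text{where }\Lambda=1+n\log m.
\end{equation}

We construct closed cubes $R_w$ of positive mass, together with generating mappings, so that $H_w$ is the homothety of $Q$ onto the concentric double $2R_w$. Suppose that $R_w$ is given. Divide it into $m^n$ congruent closed cubes, and sort these into at most $3^n$ classes according to their position indices modulo $3$. In one class the masses add up to at least $3^{-n}\mu(R_w)$. List the masses in that class as $\mu_1\geq\mu_2\geq\cdots$. Since $\sum_{i\leq m^n}1/i\leq\Lambda$, there is an index $N$ with
$$N\mu_N\geq\frac{\mu(R_w)}{3^n\Lambda}.$$
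Put $j=\lfloor N^{1/n}\rfloor$, so that $j^n\leq N\leq(2j)^n$. Let $R_{wi}$, $1\leq i\leq j^n$, be the first $j^n$ cubes on the list. Then
\begin{equation}\label{mass}
\mu(R_{wi})\geq\frac{\mu(R_w)}{6^n\Lambda\,j^n}.
\end{equation}
The doubles $2R_{wi}$ are disjoint and lie in the interior of $2R_w$.

Apply Proposition~\ref{tiling} to the fold $p_2$ and the tiling of $Q$ by $j^n$ congruent cubes. This gives a generating mapping $P$ with $j^n$ cubical holes and ratios $(1/(2j),2/j)$. Let $\Psi$ be a homeomorphism, as in Proposition~\ref{move}, that takes the cubes $H_w^{-1}(2R_{wi})$ to the holes of $P$. Then $\phi_w=P\circ\Psi$ is a generating mapping with holes $H_w^{-1}(2R_{wi})$ and ratios $(1/m,2/j)$. This completes the inductive step.

Only finitely many families $\{H_w^{-1}(2R_{wi})\}_i$ can occur, since $m$ is fixed. Using the same $\Psi$ whenever a family recurs, we obtain bounds on the dilatation and size of $\phi_w$ that are independent of $w$.

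By \eqref{mass},
$$\left(\frac{\tau_{wi}}{\tau_w}\right)^n=\frac{2^n}{j^n}\leq12^n\Lambda\,\frac{\mu(R_{wi})}{\mu(R_w)}.$$
Multiply these inequalities along a word $w$ of length $k$, and use \eqref{frostman} and \eqref{choose m}. The result is
$$\tau_w^n\leq(12^n\Lambda)^k\mu(R_w)\leq C\,(12^n\Lambda\,m^{-s})^k\leq C\,\bigl(2^{-k}t_w^\alpha\bigr)^n,$$
which is \eqref{decay}. Each $Q_w$ meets $E$, and the diameters of these cubes tend to zero, so $E_\infty\subseteq E$. Proposition~\ref{elevator} finishes the proof.
\end{proof}

The converse is a degree argument; compare \cite{KM}.

\begin{proposition}\label{converse}
Let $0<\alpha<1$. A compact set $E\subseteq\R^n$ with $\Hd^{n\alpha}(E)=0$ is removable for $\alpha$-H\"older quasiregular mappings.
\end{proposition}

\begin{proof}
Let $f$ be $\alpha$-H\"older and quasiregular on $\Omega\setminus E$, where $\Omega\supseteq E$ is open. Extend $f$ to $\Omega$ by continuity. Then $f(E)$ is a compact set of measure zero. Choose $\eta\in C_c^\infty(\Omega)$ equal to $1$ on an open set $V\supseteq E$, and put $g=\eta f$.

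Let $\psi\in C_c^\infty(\R^n\setminus f(E))$ with $0\leq\psi\leq1$. The mollifications $g_\epsilon$ have compact support, and the form $\psi\,dy_1\wedge\dots\wedge dy_n$ is exact, so $\int\psi(g_\epsilon)\det Dg_\epsilon=0$ by Stokes' theorem. For small $\epsilon$, the integrand vanishes on a fixed neighborhood of $E$. Outside that neighborhood, $g_\epsilon\to g$ uniformly and $Dg_\epsilon\to Dg$ in $L^n$. Passing to the limit gives
$$\int_{V\setminus E}\psi(f)\det Df\leq\int_{\R^n\setminus V}|\det Dg|<\infty.$$
By the area formula, $\det Df=0$ almost everywhere on the preimage of the null set $f(E)$. Letting $\psi$ increase to $1$ off $f(E)$, we conclude that $Df\in L^n(V\setminus E)$.

Since $n\alpha\leq n-1+\alpha$, we have $\Hd^{n-1+\alpha}(E)=0$. Hence $\Hd^\alpha(E\cap L)=0$ for almost every line $L$ parallel to a coordinate axis \cite[Theorem~7.7]{Mattila}, and then $\Hd^1(f(E\cap L))=0$. On almost every such line, $f$ is also locally absolutely continuous off $E$. For each segment $I=[x,y]\subseteq L\cap V$ and each coordinate $f_i$, it follows that
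$$|f_i(x)-f_i(y)|\leq\Hd^1(f_i(I))\leq\int_{I\setminus E}|Df|\,d\Hd^1.$$
Thus $f$ is absolutely continuous on almost every such line, and $f\in W^{1,n}_{\mathrm{loc}}(\Omega;\R^n)$. As $E$ has measure zero, $f$ is quasiregular on $\Omega$.
\end{proof}

\subsection{Controlling the dilatation}
Proposition~\ref{move} gives no useful estimate of $K$. To prove Theorem~\ref{quant}, we use only two holes at a time, which calls for a box that is similar to its halves. For the rest of the paper, let
$$Q=\ovl B(0,1)\qquad\text{and}\qquad S=\prod_{i=1}^n\bigl[-2^{i/n-1},2^{i/n-1}\bigr].$$

\begin{proposition}\label{pants}
Let $0<a\leq1$, let $y_+$ and $y_-$ be distinct points of $\ovl B(0,1/10)$, and put $\rho=|y_+-y_-|$. There is a $(C(n)/a)$-generating mapping for $(Q,S)$, of size at most $C(n)$, with holes $\ovl B(y_\pm,\rho/4)$ and ratios
$$\bigl(\rho/4,\ 2^{-1/(2n)}\rho^{-a}\bigr).$$
\end{proposition}

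\begin{proof}
We first treat one fixed pair of holes. The hyperplane $x_n=0$ cuts $S$ into the two boxes $\gamma_\pm(S)$, where
$$\gamma_\pm(x)=\pm\tfrac12e_n+2^{-1/n}Ux$$
and $U\in SO(n)$ permutes the coordinate axes cyclically. Let $\lambda=2^{1/(2n)}$, and let $P$ be the mapping obtained from this tiling and the fold $p_\lambda$ by Proposition~\ref{tiling}. Set $h_\pm(x)=\pm\frac12e_n+\frac14Ux$.

Fix $\epsilon>0$ with $\frac12+\epsilon<2^{1/n-1}$. Consider the following three bi-Lipschitz homeomorphisms, each increasing and piecewise affine along rays from the indicated centers.
\begin{itemize}
\item $\Psi_1\colon Q\to Q$ is the identity outside the balls $B(\pm e_n/2,1/3)$. It is radial about their centers, and shrinks $h_\pm(Q)$ homothetically to $\ovl B(\pm e_n/2,\epsilon)$.
\item $\Psi_2\colon Q\to S$ is radial about $0$ and is the identity on $\ovl B(0,\frac12+\epsilon)$.
\item $\Psi_3\colon S\to S$ is radial about $\pm e_n/2$ in $\gamma_\pm(S)$ and is the identity on $\partial\gamma_\pm(S)$. It maps $\ovl B(\pm e_n/2,\epsilon)$ onto $\gamma_\pm(\lambda^{-1}S)$, linearly on each ray.
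\end{itemize}
The composition $\Psi=\Psi_3\circ\Psi_2\circ\Psi_1$ equals $\theta$ on $\partial Q$ and $\gamma_\pm\circ(\lambda^{-1}\theta)\circ h_\pm^{-1}$ on $h_\pm(Q)$. Hence $\phi_*=P\circ\Psi$ is a generating mapping for $(Q,S)$ with holes $\ovl B(\pm e_n/2,1/4)$ and ratios $(1/4,2^{-1/(2n)})$. It depends only on $n$.

Next, define
$$\widetilde\phi(x)=\begin{cases}|x|^{-1-a}\theta(x)&\text{if }\rho\leq|x|\leq1,\\ \rho^{-a}\phi_*(x/\rho)&\text{if }|x|\leq\rho.\end{cases}$$
By \eqref{radial}, this is a $(C(n)/a)$-generating mapping. It has holes $\ovl B(\pm\rho e_n/2,\rho/4)$ and the required ratios. Moreover, $\sup|\widetilde\phi|\leq C(n)\rho^{-a}$ and $\Lip\widetilde\phi\leq C(n)\rho^{-1-a}$.

Finally we position the holes. Let $z$ be the midpoint of $y_+$ and $y_-$. Choose a skew-symmetric matrix $X$ with $|X|\leq\pi$ and $e^X(y_+-y_-)=\rho e_n$. With $\zeta(r)=\min\{1,2-2r\}$, put
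$$\chi_1(x)=x-\zeta(|x|)z,\qquad\chi_2(x)=e^{\zeta(|x|)X}x.$$
These are homeomorphisms of $Q$ that fix $\partial Q$ pointwise and are bi-Lipschitz with an absolute constant. Since $|z|\leq1/10$ and $\rho\leq1/5$, their composition $\chi_2\circ\chi_1$ equals the rigid motion $x\mapsto e^X(x-z)$ on $\ovl B(z,\rho)$. The mapping $\widetilde\phi\circ\chi_2\circ\chi_1$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
We may assume that $0\in E\subseteq\ovl B(0,1/10)$. Let $\mu$ be as in \eqref{frostman}; it has no atoms. We construct a binary tree of balls $\ovl B(x_w,r_w)$ with centers in $E$, and compact sets
$$F_w\subseteq E\cap\ovl B(x_w,r_w/10)$$
of positive mass. Start with $x_\emptyset=0$, $r_\emptyset=1$, and $F_\emptyset=E$.

Given $w$, let $\nu$ be the restriction of $\mu$ to $F_w$. The sets
$$A_j=\{(x,y)\in F_w\times F_w:2^{-j}r_w<|x-y|\leq2^{1-j}r_w\},\qquad j\geq1,$$
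cover $F_w\times F_w$ apart from the diagonal, which is null. So for some $j$,
$$(\nu\times\nu)(A_j)\geq\frac{\mu(F_w)^2}{2j^2}.$$
Partition $\R^n$ into a grid of half-open cubes of diameter $2^{-j}r_w/40$. Call a pair $(R,R')$ of these cubes \emph{linked} if $R\times R'$ meets $A_j$. Each cube belongs to at most $C(n)$ linked pairs. Let $\beta$ be the maximum of $\min\{\nu(R),\nu(R')\}$ over the linked pairs. Then
$$(\nu\times\nu)(A_j)\leq\sum_{\text{linked}}\nu(R)\nu(R')\leq\beta\sum_{\text{linked}}\bigl(\nu(R)+\nu(R')\bigr)\leq C(n)\,\beta\,\mu(F_w).$$
Take a pair attaining $\beta$, and a point $(x_{w1},x_{w2})\in A_j\cap(R\times R')$. For $i=1,2$, set
$$r_{wi}=\tfrac14|x_{w1}-x_{w2}|,\qquad F_{wi}=F_w\cap\ovl B(x_{wi},r_{wi}/10).$$
The ball $\ovl B(x_{wi},r_{wi}/10)$ contains the grid cube of $x_{wi}$, and $\log_2(r_w/r_{wi})\geq j$. Therefore
\begin{equation}\label{split}
\mu(F_{wi})\geq\beta\geq\frac{c(n)\,\mu(F_w)}{\bigl(\log_2(r_w/r_{wi})\bigr)^2}.
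\end{equation}

We claim that the radii decay at most exponentially. Let $|w|=k\geq1$, and write $r_w=2^{-kL}$. Then $L$ is the average of the $k$ logarithms that appear in \eqref{split} along $w$. The inequality of arithmetic and geometric means and \eqref{frostman} give
$$\bigl(c(n)L^{-2}\bigr)^k\leq\mu(F_w)\leq C_\mu2^{-skL}.$$
If $k\geq\log_2C_\mu$, it follows that
$$sL\leq2\log_2L+C(n)\leq\tfrac12sL+2\log_2(1/s)+C'(n).$$
Thus, for all but finitely many words,
\begin{equation}\label{radii}
r_w\geq2^{-M|w|},\qquad\text{where }M=\frac{C''(n)}{s}\log\frac{2n}{s}\geq1.
\end{equation}

Put $a=1/(4nM)$. We assign generating mappings inductively so that $Q_w=\ovl B(x_w,r_w)$. The points $H_w^{-1}(x_{w1})$ and $H_w^{-1}(x_{w2})$ lie in $\ovl B(0,1/10)$, and we let $\phi_w$ be the mapping that Proposition~\ref{pants} associates to them. Then $Q_{wi}=\ovl B(x_{wi},r_{wi})$, as required. The ratios $(t,\tau)$ of $\phi_w$ satisfy $\tau\leq2^{-1/(2n)}t^{-a}$. By \eqref{radii},
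$$\tau_w\leq2^{-|w|/(2n)}r_w^{-a}\leq2^{-|w|/(4n)}$$
for all but finitely many $w$. So \eqref{decay} holds with $\alpha=0$.

The centers $x_w$ lie in $E$ and $r_w\leq20^{-|w|}$, so $E_\infty\subseteq E$. Proposition~\ref{elevator} now yields a bounded $K$-quasiregular mapping of $\R^n\setminus E$ with no quasiregular extension, where $K\leq C(n)/a=4nC(n)M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander} J.~W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. \textbf{26} (1920).

\bibitem{Astala} K.~Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. \textbf{173} (1994).

\bibitem{ACMOU} K.~Astala, A.~Clop, J.~Mateu, J.~Orobitg, and I.~Uriarte-Tuero, \emph{Distortion of Hausdorff measures and improved Painlev\'e removability for quasiregular mappings}, Duke Math. J. \textbf{141} (2008).

\bibitem{BTW} Z.~M. Balogh, J.~T. Tyson, and K.~Wildrick, \emph{Quasiconformal mappings that highly distort dimensions of many parallel lines}, arXiv preprint, January 2016.

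\bibitem{Bishop} C.~J. Bishop, \emph{Quasiconformal mappings which increase dimension}, Ann. Acad. Sci. Fenn. Math. \textbf{24} (1999).

\bibitem{Clop} A.~Clop, \emph{Nonremovable sets for H\"older continuous quasiregular mappings in the plane}, arXiv:math/0604444.

\bibitem{CU} A.~Clop and I.~Uriarte-Tuero, \emph{Sharp nonremovability examples for H\"older continuous quasiregular mappings in the plane}, arXiv:0710.0234.

\bibitem{GV} F.~W. Gehring and J.~V\"ais\"al\"a, \emph{Hausdorff dimension and quasiconformal mappings}, J. London Math. Soc. (2) \textbf{6} (1973).

\bibitem{HZ} S.~Hencl and Y.~R.-Y. Zhang, \emph{Bounded continuous weak quasiregular mappings that fail to be quasiregular}, arXiv:2605.01535.

\bibitem{Iwaniec} T.~Iwaniec, \emph{$p$-harmonic tensors and quasiregular mappings}, Ann. of Math. (2) \textbf{136} (1992).

\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. \textbf{170} (1993).

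\bibitem{IMBook} T.~Iwaniec and G.~Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{KM} P.~Koskela and O.~Martio, \emph{Removability theorems for quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{15} (1990).

\bibitem{Martin} G.~J. Martin, \emph{The theory of quasiconformal mappings in higher dimensions, I}, arXiv:1311.0899.

\bibitem{Mattila} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{RickBook} S.~Rickman, \emph{Quasiregular mappings}, Springer-Verlag, 1993.

\bibitem{Rickman} S.~Rickman, \emph{Nonremovable Cantor sets for bounded quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{20} (1995).

\end{thebibliography}

\end{document}
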